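\documentclass[a4paper, 11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\vt}{\mathbin{\bar\otimes}}
\numberwithin{equation}{section}

\begin{document}

\title[Quasi-isometry and measure equivalence]{Quasi-isometry, measure equivalence, and complex hyperbolic lattices}
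\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a real or complex hyperbolic space.
We show that all finitely generated groups quasi-isometric to $X\times \R$ are measure equivalent to each other.
We also show that the lattices of a connected simple Lie group $H$ with infinite center are measure equivalent to those of $\Ad(H)\times \R$ exactly when $H$ has real rank one.
The proofs rest on a deformation of the complementary series of $PU(n,1)$ along almost flat bundles.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

Two uniform lattices of one connected Lie group are both quasi-isometric and measure equivalent.
Gromov \cite{gromov} proposed the second relation as a measurable counterpart of the first.
One may then ask for which spaces the finitely generated groups quasi-isometric to the space all lie in one measure equivalence class.
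For a symmetric space $X$ of non-compact type, quasi-isometric rigidity says that they do.
A Euclidean factor changes the situation.
By Kleiner and Leeb \cite{kl}, a group quasi-isometric to $X\times \R$ is, up to finite groups, a central extension of a uniform lattice by $\Z$, and by Gersten \cite{gersten}, every bounded extension of this kind occurs.
If $X$ is irreducible, Hermitian and of higher rank, then one of these extensions has property (T) while the direct product does not (\cite[Section 3.6]{bhv}), so they are not measure equivalent.
If $X$ is the hyperbolic plane, then all of them are measure equivalent (\cite{dt}, \cite{kida-split}).
We know of no answer in the literature for hyperbolic spaces of higher dimension.
We give one for every rank one symmetric space whose isometry group does not have property (T).

\begin{thm}\label{thm-qi}
Let $X$ be a real hyperbolic space of dimension at least two or a complex hyperbolic space, and let $L$ be a lattice in $\Isom(X)$.
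Then every finitely generated group quasi-isometric to $X\times \R$ is measure equivalent to $L\times \Z$.
\end{thm}

A related question is whether measure equivalence can tell a simple Lie group with infinite center from the product of its adjoint group with $\R$.
The answer is as follows.

\begin{thm}\label{thm-lie}
Let $H$ be a connected simple Lie group with infinite center.
The lattices of $H$ are measure equivalent to the lattices of $\Ad(H)\times \R$ if and only if $H$ has real rank one.
\end{thm}

The new case is that of the infinite covers of $PU(n,1)$ with $n\geq 2$.
Both theorems come from one statement about central extensions.
Let $1\to C\to E\to \Gamma \to 1$ be a central extension of countable groups.
It is called \emph{bounded} if it is defined by a $2$-cocycle taking finitely many values.
This is automatic if $\Gamma$ is word hyperbolic and $C$ is finitely generated (\cite{nr}).
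We say that the extension \emph{splits over} a probability measure preserving (p.m.p.) action of $\Gamma$ on $\Omega$ if, letting $E$ act on $\Omega$ through $\Gamma$, there is a measurable cocycle $\beta \colon E\times \Omega \to C$ with $\beta(a,\omega)=a$ for $a\in C$.

\begin{thm}\label{thm-split}
Let $\Gamma$ be a discrete group of isometries of a real or complex hyperbolic space.
Then every bounded central extension $1\to C\to E\to \Gamma \to 1$ splits over some free p.m.p.\ action of $\Gamma$.
Consequently $E$ and $C\times \Gamma$ have orbit equivalent free p.m.p.\ actions.
\end{thm}

Series \cite{series} observed that extensions split over free actions of free groups, and Kida \cite{kida-split} proved the splitting of central extensions over all treeable actions.
This does not apply to complex hyperbolic lattices in dimension $n\geq 2$, which are not treeable because their $n$-th $\ell^2$-Betti number is positive (\cite{gab}).
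For the universal cover of $PU(n,1)$, the Haagerup property was proved in \cite[Chapter 4]{ccjjv}, and Kida \cite{kida-stable} showed that $E$ is measure equivalent to $E\times \Z$ whenever $(E,C)$ fails relative property (T).
Neither result compares $E$ with $C\times \Gamma$.

\begin{rem}
A class which is a sum of cup products of classes of degree one is pulled back from a free abelian group, so it splits for reasons of amenability.
Stover and Toledo \cite{st} showed that the K\"ahler class of certain arithmetic lattices is virtually of this form, and this suggests another route to Theorem \ref{thm-lie}.
It does not reach Theorem \ref{thm-qi}, which concerns all classes of all uniform lattices, including lattices for which no finite index subgroup with positive first Betti number is known.
We do not treat unbounded extensions of non-uniform lattices.
\end{rem}

The analytic input for Theorem \ref{thm-split} is a dilation theorem with a power rate.
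For a map $\rho$ from a group into the unitary group $U(M)$ of a von Neumann algebra, we set
\[\df(\rho)=\sup_{g,h}\Vert \rho(gh)-\rho(g)\rho(h)\Vert .\]
A map $\Phi$ from a group into $M$ is \emph{positive definite} if all the matrices $[\Phi(g_i^{-1}g_j)]_{i,j}$ are positive, and is \emph{normalized} if $\Phi(e)=1$.

\begin{thm}\label{thm-dil}
Let $\Gamma$ be a discrete group of isometries of a real or complex hyperbolic space.
There are constants $K_\gamma$, $\gamma \in \Gamma$, with the following property:
If $M$ is a von Neumann algebra with separable predual, $\delta>0$, and $\rho \colon \Gamma \to U(M)$ satisfies $\df(\rho)\leq \delta$, then there is a normalized positive definite map $\Phi \colon \Gamma \to M$ with
\[\Vert \Phi(\gamma)-\rho(\gamma)\Vert \leq K_\gamma \delta^{1/5}\quad \text{for all } \gamma \in \Gamma .\]
\end{thm}

Approximations of this type, without a rate, follow from the lifting property of the full group $C^*$-algebra.
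They were used by Ioana, Spaas and Wiersma \cite{isw}, and Fournier-Facio and Willett \cite{fw} established the lifting property for $3$-manifold groups, among others.
Our application needs the rate.

We sketch the proof.
An approximate representation of a uniform lattice gives an almost flat bundle, as in \cite{cgm}.
Such a bundle is flat along each geodesic, and this turns $\rho$ into an exact cocycle over the space of geodesics.
This step is a smooth, quantitative instance of splitting over a one-dimensional groupoid (compare \cite{series}, \cite{kida-split}).
The inner product of the complementary series $\pi_t$ is an integral over the same space.
Inserting the cocycle in that integral, we correct $\pi_t\otimes \rho$ so that its defect drops from $\delta$ to about $t^{-4}\delta^2$.
We iterate, as in the defect diminishing arguments of \cite{kaz} and \cite{dglt}, but we use a new tensor factor $\pi_t$ at each step and let $t$ tend to zero.
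This proves Theorem \ref{thm-dil}.
It provides positive definite functions on $E$ which are close to $1$ and have prescribed central characters.
The phases of the associated Gaussian processes then determine the cocycle $\beta$, one ternary digit at a time.

Section \ref{sec-ball} collects estimates on the boundary of the complex ball, and Section \ref{sec-mult} treats the complementary series.
Theorem \ref{thm-dil} is proved in Section \ref{sec-dil}, Theorem \ref{thm-split} in Section \ref{sec-split}, and Theorems \ref{thm-qi} and \ref{thm-lie} in Section \ref{sec-me}.

We write $a\lesssim b$ if $a\leq Kb$ for a constant $K$ depending only on the dimension and on the choices fixed at the beginning of Section \ref{sec-dil}.
Subscripts indicate further dependence.
Smoothness of operator-valued functions refers to the norm.

\section{The complex ball and its boundary}\label{sec-ball}

\subsection{Terminology}

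The isometry group of any real or complex hyperbolic space is a closed subgroup of that of a complex hyperbolic space of dimension at least two.
We therefore fix $n\geq 2$ and work with the unit ball $\B$ of $\C^n$, for which we refer to \cite{rudin}.
Let $o$ be the origin, $S$ the unit sphere, and $\nu$ the rotation invariant probability measure on $S$.
The group $G=PU(n,1)$ acts on $\B$, preserving the metric $d$ with $d(o,z)=\tanh^{-1}|z|$, whose sectional curvatures are at most $-1$.

For $a\in \B$, the involution in $G$ exchanging $o$ and $a$ is
\[\varphi_a(z)=\frac{a-P_az-(1-|a|^2)^{1/2}(z-P_az)}{1-\langle z,a\rangle},\]
where $P_a$ is the orthogonal projection onto $\C a$.
For $\xi,\eta \in S$ and $g\in G$ with $a=g^{-1}o$, we set
\[D(\xi,\eta)=|1-\langle \xi,\eta \rangle|,\qquad j_g(\xi)=\frac{(1-|a|^2)^{1/2}}{|1-\langle \xi,a\rangle|}.\]
We then have (\cite[2.2.2, 3.3.8 and 5.1.4]{rudin})
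\begin{gather}
D(g\xi,g\eta)=j_g(\xi)j_g(\eta)D(\xi,\eta),\qquad \int_Sf(g\xi)j_g(\xi)^{2n}\, d\nu(\xi)=\int_Sf\, d\nu,\label{eq-cov}\\
\nu(\{\, \eta \in S\mid D(\xi,\eta)\leq r\, \})\lesssim r^n.\label{eq-vol}
\end{gather}

\subsection{Horizontal derivatives}

For $j<k$, the complex vector field $L_{jk}=\bar\xi_k\partial_{\xi_j}-\bar\xi_j\partial_{\xi_k}$ is tangent to $S$.
We write $Z^\alpha$ for a product of $|\alpha|$ fields taken from the $L_{jk}$ and their conjugates.
The operator
\[\mathcal{L}=1-\sum_{j<k}(L_{jk}\bar L_{jk}+\bar L_{jk}L_{jk})\]
is real, symmetric and $U(n)$-invariant.
Let $L^2(S)=\bigoplus_{p,q\geq 0}\mathcal{H}_{pq}$ be the decomposition into spherical harmonics of bidegree $(p,q)$.
Evaluating on $\xi_1^p\bar\xi_2^q$, we see that $\mathcal{L}$ acts on $\mathcal{H}_{pq}$ by
\[\mu_{pq}=1+2pq+(n-1)(p+q)\geq (p+1)(q+1).\]

\begin{lem}\label{lem-hor}
For all $\xi,\eta \in S$ with $\xi \neq \eta$ and all $a\in \B$, we have
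\begin{enumerate}
\item[(i)] $|Z^\alpha_\xi Z^\beta_\eta (1-\langle \xi,\eta \rangle)|\lesssim_{\alpha,\beta}D(\xi,\eta)^{1-(|\alpha|+|\beta|)/2}$; and
\item[(ii)] $|Z^\alpha \varphi_a(\xi)|\lesssim_\alpha (1-|a|^2)^{-|\alpha|/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
On a holomorphic function, $\bar L_{jk}$ vanishes, and $L_{jk}$ is the derivative along a vector $V$ with $|V|\leq 1$ and $\langle V,\xi \rangle=0$.
For $|b|\leq 1$, we have
\begin{equation}\label{eq-V}
|\langle V,b\rangle|\leq |b-\xi|\leq (2|1-\langle \xi,b\rangle|)^{1/2}.
\end{equation}
This gives (i) for one derivative.
For two or more, the left hand side of (i) is bounded and the right hand side is bounded below.

Write $\varphi_a=Q/\Delta$ with $\Delta(\xi)=1-\langle \xi,a\rangle$.
Both $Q$ and $\Delta$ are affine with bounded coefficients.
On $S$ we have $|Q|=|\Delta|$ and $1-|a|^2\leq 2|\Delta|$.
We also have $|P_aV|\lesssim |\Delta|^{1/2}$, by (\ref{eq-V}) if $|a|\geq 1/2$, and because $|\Delta|\geq 1/2$ otherwise.
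Hence $|Z^\alpha Q|$ and $|Z^\alpha \Delta|$ are $\lesssim_\alpha |\Delta|^{1-|\alpha|/2}$.
The quotient rule gives $|Z^\alpha \varphi_a|\lesssim_\alpha |\Delta|^{-|\alpha|/2}$, and (ii) follows.
\end{proof}

Let $S^{(2)}$ be the set of pairs of distinct points of $S$, which we regard as the space of oriented geodesics of $\B$.

\begin{defn}
Let $M$ be a von Neumann algebra.
A smooth function $m\colon S^{(2)}\to M$ is a \emph{symbol} if the quantity
\[\Vert m\Vert_\sym =\max_{|\alpha|,|\beta|\leq 2n}\ \sup_{(\xi,\eta)\in S^{(2)}}D(\xi,\eta)^{(|\alpha|+|\beta|)/2}\, \Vert Z^\alpha_\xi Z^\beta_\eta m(\xi,\eta)\Vert \]
is finite.
We set $m^\dagger(\xi,\eta)=m(\eta,\xi)^*$, and $(g\cdot m)(\xi,\eta)=m(g^{-1}\xi,g^{-1}\eta)$ for $g\in G$.
\end{defn}

By the Leibniz rule, $\Vert m_1m_2\Vert_\sym \lesssim \Vert m_1\Vert_\sym \Vert m_2\Vert_\sym$.
The functions $m^\dagger$ and $g\cdot m$ are again symbols, the latter because $g$ is a diffeomorphism of $S$ preserving the span of the $L_{jk}$.

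\subsection{Nearest point projections}

For $b\in \B$ and $(\xi,\eta)\in S^{(2)}$, let $q_b(\xi,\eta)$ be the point nearest to $b$ on the geodesic joining $\xi$ and $\eta$.
It is $G$-equivariant, symmetric in $\xi$ and $\eta$, and $1$-Lipschitz in $b$.
Put $\zeta=(1-\langle \xi,\eta \rangle)/D(\xi,\eta)$.
In homogeneous coordinates, the geodesic is $\tau \mapsto e^\tau(\xi,1)+e^{-\tau}\zeta(\eta,1)$, and the hyperbolic cosine of its distance to $b$ is a constant multiple of
\[|e^\tau(1-\langle \xi,b\rangle)+e^{-\tau}\zeta(1-\langle \eta,b\rangle)|.\]
This is smallest when the two terms have the same modulus.
Therefore
\begin{equation}\label{eq-foot}
q_b(\xi,\eta)=\frac{|1-\langle \eta,b\rangle|\, \xi+\zeta \, |1-\langle \xi,b\rangle|\, \eta}{|1-\langle \eta,b\rangle|+\zeta \, |1-\langle \xi,b\rangle|}.
\end{equation}
This formula defines a smooth $\B$-valued map on the set $\mathcal{T}$ of triples $(b,\xi,\eta)\in \overline{\B}\times S\times S$ of distinct points.

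\begin{lem}\label{lem-foot}
Let $x,x'\in \B$ be within distance $R$ of $o$.
Let $\Theta \colon \B \times \B \to M$ be a smooth function whose covariant derivatives of order $0,\ldots,4n$ have norm at most $\varepsilon$ at all pairs of points within distance $2R$ of each other.
Then $m=\Theta(q_x,q_{x'})$ is a symbol with $\Vert m\Vert_\sym \lesssim_R\varepsilon$.
\end{lem}

\begin{proof}
Fix $(\xi_0,\eta_0)\in S^{(2)}$, and set $a=q_o(\xi_0,\eta_0)$ and $\varphi=\varphi_a$.
The map $\varphi$ sends our geodesic to a diameter, with endpoints $\xi_1=\varphi(\xi_0)$ and $-\xi_1=\varphi(\eta_0)$.
Let $y$ be one of $o,x,x'$, and put $b=\varphi(y)$.
By (\ref{eq-foot}),
\[q_b(\xi_1,-\xi_1)=(\tanh \tau)\, \xi_1,\quad \text{where}\quad e^{2\tau}=\frac{|1+\langle \xi_1,b\rangle|}{|1-\langle \xi_1,b\rangle|}.\]
We have $\tau=0$ for $y=o$, and hence $|\tau|\leq d(o,y)$ in general.
The sum of the two numbers $|1\pm \langle \xi_1,b\rangle|$ is at least $2$, so both are at least $e^{-2d(o,y)}$.

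We draw two conclusions.
First, taking $y=o$, so that $b=a$, we get from (\ref{eq-cov}) that
\begin{equation}\label{eq-Da}
D(\xi_0,\eta_0)=\frac{2(1-|a|^2)}{|1-\langle \xi_1,a\rangle|\, |1+\langle \xi_1,a\rangle|}\leq 2(1-|a|^2).
\end{equation}
Second, the triples $(\varphi(x),\xi_1,-\xi_1)$ and $(\varphi(x'),\xi_1,-\xi_1)$ lie in a compact subset of $\mathcal{T}$ depending only on $R$.
Since $\varphi$ is an isometry, the function
\[f=\Theta(\varphi \circ q_{\varphi(x)},\varphi \circ q_{\varphi(x')})\]
has all its derivatives of order at most $4n$ at $(\xi_1,-\xi_1)$ of norm $\lesssim_R\varepsilon$.
By equivariance, $m(\xi,\eta)=f(\varphi(\xi),\varphi(\eta))$.
The chain rule and Lemma \ref{lem-hor} (ii) give
\[\Vert Z^\alpha_\xi Z^\beta_\eta m(\xi_0,\eta_0)\Vert \lesssim_R\varepsilon \, (1-|a|^2)^{-(|\alpha|+|\beta|)/2}\]
for $|\alpha|,|\beta|\leq 2n$, and (\ref{eq-Da}) completes the proof.
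\end{proof}

\section{Multipliers of the complementary series}\label{sec-mult}

In this section $0<t\leq 1/4$ and $s=n-2t$, so that $3/2\leq s<n$.
No implied constant depends on $t$.

The integral operator on $L^2(S)$ with kernel $D^{-2t}$ acts on $\mathcal{H}_{pq}$ by the scalar
\[\lambda_{pq}=\frac{\Gamma(n)\Gamma(n-2t)}{\Gamma(t)^2}\cdot \frac{\Gamma(p+t)\Gamma(q+t)}{\Gamma(p+n-t)\Gamma(q+n-t)},\]
where $\Gamma(\cdot)$ is Euler's function (\cite{jw}, \cite[Corollary 5.3]{fl}).
Since $1/\Gamma(t)\geq t$, Stirling's formula gives
\begin{equation}\label{eq-lam}
\lambda_{pq}\gtrsim t^2((p+1)(q+1))^{-s}\geq t^2\mu_{pq}^{-s}.
\end{equation}
Let $H_t$ be the completion of $L^2(S)$ for the inner product
\[\langle f,f'\rangle_t=\iint f(\eta)\overline{f'(\xi)}\, D(\xi,\eta)^{-2t}\, d\nu(\xi)\, d\nu(\eta).\]
By (\ref{eq-cov}), the formula $(\pi_t(g^{-1})f)(\xi)=j_g(\xi)^{2n-2t}f(g\xi)$ defines a unitary representation of $G$ on $H_t$, which belongs to the complementary series.
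Let $1_t\in H_t$ be the positive constant function of norm one.
Then $\langle \pi_t(g^{-1})1_t,1_t\rangle_t=\int j_g^{2n-2t}\, d\nu$, and $\int j_g^{2n}\, d\nu=1$.
Hence
\begin{equation}\label{eq-sph}
|1-\langle \pi_t(g)1_t,1_t\rangle_t|\lesssim_gt.
\end{equation}

Let $M$ be a von Neumann algebra acting on a Hilbert space $\mathcal{K}$.
We write $\pi_t(g)$ also for $\pi_t(g)\otimes 1$, and $b$ for $1\otimes b$ if $b\in M$.

\begin{prop}\label{prop-mult}
For any symbol $m\colon S^{(2)}\to M$, there is a unique $T(m)\in B(H_t)\vt M$ such that
\[\langle T(m)f,f'\rangle_t=\iint \langle m(\xi,\eta)f(\eta),f'(\xi)\rangle \, D(\xi,\eta)^{-2t}\, d\nu(\xi)\, d\nu(\eta)\]
for $f,f'\in L^2(S,\mathcal{K})$.
The map $T$ is linear and satisfies the following:
\begin{enumerate}
\item[(i)] $\Vert T(m)\Vert \lesssim t^{-2}\Vert m\Vert_\sym$.
\item[(ii)] $T(1)=1$, $T(bmb')=bT(m)b'$ for $b,b'\in M$, and $T(m)^*=T(m^\dagger)$.
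\item[(iii)] $\pi_t(g)T(m)\pi_t(g)^*=T(g\cdot m)$ for $g\in G$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume $\Vert m\Vert_\sym \leq 1$.
Choose a smooth function $\psi$ supported in $[1,16]$ with $\sum_{j\in \Z}\psi(4^jr)=1$ for $r>0$.
Since $D\leq 2$, we have
\[mD^{-2t}=\sum_{j\geq 0}k_j,\qquad k_j=\psi(4^jD)D^{-2t}m.\]
The kernel $k_j$ is smooth on $S\times S$ and is supported where $4^{-j}\leq D\leq 4^{2-j}$.
By Lemma \ref{lem-hor} (i) and the definition of a symbol, each horizontal derivative costs a factor $2^j$, so
\[\Vert \mathcal{L}_\xi^a\mathcal{L}_\eta^bk_j\Vert \lesssim 4^{j(2t+a+b)}\quad \text{for } a,b\in \{0,n\}.\]
Let $\Op(k_j)$ be the integral operator on $L^2(S,\mathcal{K})$ with kernel $k_j$.
Schur's test and (\ref{eq-vol}) give
\[\Vert \mathcal{L}^a\Op(k_j)\mathcal{L}^b\Vert \lesssim 4^{j(a+b-s)}.\]
In particular, $\sum_j\Op(k_j)$ converges in norm on $L^2(S,\mathcal{K})$.

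For $i\geq 0$, let $V_i$ be the sum of the spaces $\mathcal{H}_{pq}\otimes \mathcal{K}$ with $4^i\leq \mu_{pq}<4^{i+1}$.
These spaces are mutually orthogonal both in $L^2(S,\mathcal{K})$ and in $H_t\otimes \mathcal{K}$.
Take $f\in V_i$ and $f'\in V_{i'}$, and write $l_+=\max \{l,0\}$.
We choose $b=n$ if $i>j$ and $b=0$ otherwise, and choose $a$ in the same way from $i'$.
This yields
\[|\langle \Op(k_j)f,f'\rangle_{L^2}|\lesssim 4^{-js}\, 4^{-n(i-j)_+}\, 4^{-n(i'-j)_+}\Vert f\Vert_{L^2}\Vert f'\Vert_{L^2}.\]
By (\ref{eq-lam}), $\Vert f\Vert_{L^2}\lesssim t^{-1}2^{is}\Vert f\Vert_t$, and similarly for $f'$.
For any integer $l$, we have $2^{ls}4^{-nl_+}\leq 2^{-|l|}$, because $1\leq s\leq 2n-1$.
Therefore
\[\sum_j|\langle \Op(k_j)f,f'\rangle_{L^2}|\lesssim t^{-2}\sum_j2^{-|i-j|-|i'-j|}\Vert f\Vert_t\Vert f'\Vert_t\lesssim t^{-2}\, \frac{1+|i-i'|}{2^{|i-i'|}}\, \Vert f\Vert_t\Vert f'\Vert_t.\]
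The last coefficient is summable in $i-i'$.
The form in the statement thus has norm $\lesssim t^{-2}$ on $H_t\otimes \mathcal{K}$, and defines $T(m)$.
This operator commutes with $1\otimes M'$, so it lies in $B(H_t)\vt M$.
Assertion (ii) is read off from the defining formula, and (iii) follows from it by (\ref{eq-cov}).
\end{proof}

The map $T$ is not multiplicative, but it is so to first order near the constants.

\begin{cor}\label{cor-mult}
Let $m_1$ and $m_2$ be symbols, and suppose that $\Vert m_i-b_i\Vert_\sym \leq \varepsilon$ for some $b_1,b_2\in M$.
Then $\Vert T(m_1)T(m_2)-T(m_1m_2)\Vert \lesssim t^{-4}\varepsilon^2$.
\end{cor}

\begin{proof}
Put $r_i=m_i-b_i$.
By Proposition \ref{prop-mult} (ii), the difference equals $T(r_1)T(r_2)-T(r_1r_2)$.
Now apply (i).
\end{proof}

\section{Dilation of approximate representations}\label{sec-dil}

We fix a torsion-free uniform lattice $\Lambda$ in $G$ (\cite{borel}) and a finite generating set $\Sigma$ of $\Lambda$.
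The action of $\Lambda$ on $\B$ is free.
We can thus fix a compactly supported smooth function $\chi \geq 0$ on $\B$ with $\chi(o)=1$ such that its translates $\chi_g(x)=\chi(g^{-1}x)$ satisfy $\sum_{g\in \Lambda}\chi_g^2=1$.
We also fix an open metric ball $U_0$ around $o$ which contains $\Sigma o$ and whose $\Lambda$-translates cover $\B$.
Let $F$ be the finite set of all $g\in \Lambda$ such that the support of $\chi_g$ meets $U_0$.
It contains $e$ and $\Sigma$.

A map $\rho$ from a symmetric subset of $\Lambda$ containing $e$ into $U(M)$ is called \emph{symmetric} if $\rho(e)=1$ and $\rho(g^{-1})=\rho(g)^*$.
We write $O(\delta)$ for a smooth function or form whose covariant derivatives of each order $l\geq 0$ have norm $\lesssim_l\delta$.

\subsection{Almost flat bundles}

The construction in this subsection is the usual passage between approximate representations and almost flat bundles (see \cite{cgm}).
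We include it because we need control of derivatives.

Let $\rho$ be a symmetric map defined at least on $F^{-1}F$.
For $x\in \B$ and $y\in \Lambda$, we define a self-adjoint matrix and a column with entries in $M$,
\[a(x)=[\chi_g(x)\chi_h(x)\rho(g^{-1}h)]_{g,h\in \Lambda},\qquad v_y(x)=(\chi_g(x)\rho(g^{-1}y))_{g\in \Lambda}.\]
The matrix makes sense for all $x$, and the column is used only where its non-zero entries are defined.
The number of non-zero entries is bounded.
We have $v_y^*v_y=1$ and $v_y^*dv_y=\sum_g\chi_g\, d\chi_g=0$.
If $\lambda$ is the left regular representation of $\Lambda$, then
\[a(gx)=\lambda_ga(x)\lambda_g^*,\qquad v_{gy}(gx)=\lambda_gv_y(x).\]
Let $p(x)$ be the spectral projection of $a(x)$ for the interval $(1/2,\infty)$.

\begin{lem}\label{lem-frame}
There is $\delta_0>0$ with the following property:
Let $\delta \leq \delta_0$, let $U\subset \B$ be open, and let $y\in \Lambda$.
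Suppose that $\Vert \rho(g^{-1}h)-\rho(g^{-1}y)\rho(y^{-1}h)\Vert \leq \delta$ whenever the supports of $\chi_g$ and $\chi_h$ meet $U$.
Then on $U$, the function $p$ is smooth, and $w_y=pv_y(v_y^*pv_y)^{-1/2}$ is well defined and satisfies
\[w_y^*w_y=1,\qquad w_yw_y^*=p,\qquad w_y=v_y+O(\delta),\qquad w_y^*dw_y=O(\delta).\]
\end{lem}

\begin{proof}
The hypothesis gives $a=v_yv_y^*+O(\delta)$ on $U$, and $v_yv_y^*$ is a projection with bounded derivatives.
For small $\delta$, we can write $p$ as the integral of the resolvent of $a$ over the circle $|z-1|=1/2$.
It follows that $p=v_yv_y^*+O(\delta)$, and then that $w_y=v_y+O(\delta)$.
The column $w_y$ is an isometry.
Its range projection is dominated by $p$ and is at distance less than $1$ from $p$, so it equals $p$.
The last assertion follows from $v_y^*dv_y=0$.
\end{proof}

Suppose that $p$ is smooth on $\B$.
We give the bundle defined by $p$ the connection $p\circ d$, which reads $d+A_y$ with $A_y=w_y^*dw_y$ in the frame $w_y$.
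Let $P(x,x')\in B(\ell^2\Lambda)\vt M$ be the parallel transport from $x'$ to $x$ along the geodesic segment.
It is a partial isometry from $p(x')$ onto $p(x)$, and we have
\[P(x,x')^*=P(x',x),\qquad P(gx,gx')=\lambda_gP(x,x')\lambda_g^*.\]
Moreover,
\begin{equation}\label{eq-line}
P(x,x')P(x',x'')=P(x,x'')\quad \text{if $x$, $x'$ and $x''$ lie on one geodesic.}
\end{equation}

\begin{lem}\label{lem-unif}
Let $\rho \colon F^{-1}F\to U(M)$ be symmetric, with $\Vert \rho(g^{-1}h)-\rho(g)^*\rho(h)\Vert \leq \delta \leq \delta_0$ for $g,h\in F$.
Then there is a symmetric map $\rho'\colon \Lambda \to U(M)$ with $\df(\rho')\lesssim \delta$ and $\Vert \rho'(g)-\rho(g)\Vert \lesssim \delta$ for $g\in \Sigma$.
\end{lem}

\begin{proof}
Lemma \ref{lem-frame} applies with $U=U_0$ and $y=e$.
On $U_0$, the curvature $dA_e+A_e\wedge A_e$ has norm $\lesssim \delta$.
By equivariance, $p$ is smooth and this bound holds on all of $\B$.

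Let $\e_g$ be the column with entry $1$ at $g$ and $0$ elsewhere.
Since $\chi(o)=1$, we have $p(go)=\e_g\e_g^*$.
Hence $\rho'(g)=\e_e^*P(o,go)\e_g$ is unitary, $\rho'$ is symmetric, and $\rho'(g)\rho'(h)\rho'(gh)^*$ is the holonomy around the geodesic triangle with vertices $o$, $go$ and $gho$.
The geodesic cone from one vertex over the opposite side has curvature at most $-1$, so its area is at most $\pi$ by the Gauss--Bonnet theorem.
By the variation formula for parallel transport, the holonomy of a unitary connection around a disc differs from $1$ by at most the area times the supremum of the norm of the curvature.
Thus $\df(\rho')\lesssim \delta$.

For $g\in \Sigma$, the segment from $o$ to $go$ lies in $U_0$, and $w_e(o)=\e_e$.
Therefore
\[\rho'(g)=\bigl(w_e(o)^*P(o,go)w_e(go)\bigr)\bigl(w_e(go)^*\e_g\bigr).\]
Up to errors $\lesssim \delta$, the first factor is $1$ and the second is $v_e(go)^*\e_g=\rho(g)$.
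\end{proof}

\subsection{Splitting over the space of geodesics}

The next proposition replaces an approximate representation by an exact cocycle over $S^{(2)}$.

\begin{prop}\label{prop-geo}
Let $\rho \colon \Lambda \to U(M)$ be symmetric with $\df(\rho)\leq \delta \leq \delta_0$.
Then there are symbols $W_{y,y'}$, $y,y'\in \Lambda$, such that for all $g,y,y',y''\in \Lambda$,
\begin{enumerate}
\item[(i)] $W_{y,y}=1$, $W_{y,y'}W_{y',y''}=W_{y,y''}$ and $W_{y,y'}^\dagger=W_{y',y}$;
\item[(ii)] $g\cdot W_{y,y'}=W_{gy,gy'}$; and
\item[(iii)] $\Vert W_{y,y'}-\rho(y^{-1}y')\Vert_\sym \lesssim_{y,y'}\delta$.
\end{enumerate}
\end{prop}

\begin{proof}
Lemma \ref{lem-frame} now applies with $U=\B$ and with every $y\in \Lambda$.
We set
\[\Theta_{y,y'}(x,x')=w_y(x)^*P(x,x')w_{y'}(x'),\qquad W_{y,y'}=\Theta_{y,y'}(q_{yo},q_{y'o}).\]
The points $q_{yo}(\xi,\eta)$, $y\in \Lambda$, lie on one geodesic and do not change when $\xi$ and $\eta$ are exchanged.
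Assertion (i) therefore follows from (\ref{eq-line}) and $w_{y'}w_{y'}^*=p$.
Assertion (ii) follows from the equivariance of $w$, $P$ and $q$.

To prove (iii), we write
\[\Theta_{y,y'}(x,x')=\bigl(w_y(x)^*P(x,x')w_y(x')\bigr)\bigl(w_y(x')^*w_{y'}(x')\bigr).\]
The first factor is obtained by solving, along the segment from $x'$ to $x$, a linear differential equation whose coefficient is $A_y=O(\delta)$.
The space $\B$ is homogeneous, so smooth dependence on the endpoints shows that this factor is $1+O(\delta)$ on the set $\{d(x,x')\leq 2R\}$, with constants depending on $R$.
For the second factor, we have on all of $\B$
\[w_y^*w_{y'}=\sum_g\chi_g^2\, \rho(y^{-1}g)\rho(g^{-1}y')+O(\delta)=\rho(y^{-1}y')+O(\delta).\]
We apply Lemma \ref{lem-foot} to $\Theta_{y,y'}-\rho(y^{-1}y')$, with $R=\max \{d(o,yo),d(o,y'o)\}$.
\end{proof}

\subsection{Reduction of the defect}

\begin{prop}\label{prop-step}
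There is $c_0>0$ with the following property:
Let $0<t\leq 1/4$, and let $\rho \colon \Lambda \to U(M)$ be symmetric with $\df(\rho)\leq \delta \leq c_0t^2$.
Then there is a symmetric map $\rho'\colon \Lambda \to U(B(H_t)\vt M)$ such that
\[\df(\rho')\lesssim t^{-4}\delta^2\quad \text{and}\quad \Vert \rho'(g)-\pi_t(g)\otimes \rho(g)\Vert \lesssim_gt^{-2}\delta \quad \text{for } g\in \Lambda.\]
\end{prop}

\begin{proof}
With the symbols of Proposition \ref{prop-geo}, we set $\rho_1(g)=T(W_{e,g})\pi_t(g)$.
By Proposition \ref{prop-mult}, we have $\rho_1(e)=1$ and
\[\Vert \rho_1(g)-\pi_t(g)\otimes \rho(g)\Vert \lesssim_gt^{-2}\delta.\]
The same proposition gives
\begin{align*}
\rho_1(g)^*&=\pi_t(g^{-1})T(W_{g,e})=T(W_{e,g^{-1}})\pi_t(g^{-1})=\rho_1(g^{-1}),\\
\rho_1(g)\rho_1(h)&=T(W_{e,g})T(W_{g,gh})\pi_t(gh).
\end{align*}
Since $W_{e,g}W_{g,gh}=W_{e,gh}$, Corollary \ref{cor-mult} implies
\[\Vert \rho_1(g)\rho_1(h)-\rho_1(gh)\Vert \lesssim_{g,h}t^{-4}\delta^2.\]

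Let $c_0$ be small.
For $g\in F^{-1}F$, the last inequality with $h=g^{-1}$, applied to $g$ and to $g^{-1}$, shows that $\rho_1(g)$ is invertible and differs from the unitary $\rho_2(g)$ of its polar decomposition by $\lesssim t^{-4}\delta^2$.
The map $\rho_2$ is symmetric and satisfies the hypothesis of Lemma \ref{lem-unif}, with a constant multiple of $t^{-4}\delta^2$ in place of $\delta$.
That lemma provides $\rho'$, with the required defect and with the second inequality for $g\in \Sigma$.
Both $\rho'$ and $\pi_t\otimes \rho$ are symmetric and have defect $\lesssim t^{-2}\delta$.
The second inequality thus extends to all $g$, by induction on word length.
\end{proof}

\begin{prop}\label{prop-lattice}
Let $\delta>0$ and let $\rho \colon \Lambda \to U(M)$ be any map with $\df(\rho)\leq \delta$.
Then there is a normalized positive definite map $\Psi \colon \Lambda \to M$ with $\Vert \Psi(g)-\rho(g)\Vert \lesssim_g\delta^{1/5}$ for $g\in \Lambda$.
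\end{prop}

\begin{proof}
We may assume that $\delta$ is small, since otherwise $\Psi=1$ works.
The group $\Lambda$ has no element of order two.
We can thus make $\rho$ symmetric by changing each value by at most $2\delta$, which multiplies the bound on the defect by at most $7$.
So we assume that $\rho$ is symmetric.

Put $M_1=M$, $\rho_1=\rho$ and $\delta_1=\delta$.
Given a symmetric $\rho_k\colon \Lambda \to U(M_k)$ with $\df(\rho_k)\leq \delta_k$, we apply Proposition \ref{prop-step} with $t_k=\delta_k^{1/5}$.
We obtain $\rho_{k+1}$ with values in $M_{k+1}=B(H_{t_k})\vt M_k$ and with defect $\lesssim \delta_k^{6/5}$.
If $\delta$ is small enough, then the hypothesis $\delta_k\leq c_0t_k^2$ holds at every step and we may take $\delta_{k+1}=\delta_k/2$.

Let $\mathsf{E}_k\colon M_{k+1}\to M_k$ be the slice map given by the vector $1_{t_k}$.
It is unital and completely positive.
By (\ref{eq-sph}),
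\[\Vert \mathsf{E}_k(\rho_{k+1}(g))-\rho_k(g)\Vert \lesssim_gt_k+t_k^{-2}\delta_k\lesssim \delta_k^{1/5}.\]
The maps $\Psi_k=\mathsf{E}_1\circ \cdots \circ \mathsf{E}_{k-1}\circ \rho_k$ therefore converge pointwise in norm to a normalized map $\Psi \colon \Lambda \to M$ satisfying the required inequality.
For $g_1,\ldots,g_r\in \Lambda$, the matrix $[\rho_k(g_i^{-1}g_j)]$ is within $r\delta_k$ of the positive matrix $[\rho_k(g_i)^*\rho_k(g_j)]$.
It follows that $\Psi$ is positive definite.
\end{proof}

\subsection{Arbitrary discrete groups}

We pass from $\Lambda$ to other groups by induction.
The extraction of Fourier coefficients in the following proof is a standard device going back to Haagerup \cite{haa}.

\begin{proof}[Proof of Theorem \ref{thm-dil}]
We may assume that $\Gamma$ is a discrete subgroup of $I=\Isom(\B)$ and that $\delta \leq 1$.
The group $\Lambda$ is a uniform lattice in $I$.
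We let $\Gamma$ act on $I$ on the left and $\Lambda$ on the right, and choose a Borel map $\kappa \colon I\to \Gamma$ with $\kappa(\gamma x)=\gamma \kappa(x)$.

Let $\mathcal{D}$ be the algebra of $\Gamma$-invariant functions in $L^\infty(I,M)$, on which $\Lambda$ acts by $\alpha_g(f)(x)=f(xg)$.
Let $u_g$ be the canonical unitaries of the crossed product $\mathcal{D}\rtimes \Lambda$, and $\mathsf{E}$ the conditional expectation onto $\mathcal{D}$.
We define $b_g\in \mathcal{D}$ by $b_g(x)=\rho(\kappa(x)^{-1}\kappa(xg))$.
The map $g\mapsto b_gu_g$ has defect at most $\delta$.
Let $\Psi \colon \Lambda \to \mathcal{D}\rtimes \Lambda$ be the map associated with it by Proposition \ref{prop-lattice}, and put $f_g=\mathsf{E}(\Psi(g)u_g^*)$.
Then $f_e=1$ and $\Vert f_g-b_g\Vert \lesssim_g\delta^{1/5}$.
For $g,h\in \Lambda$, we have
\[\alpha_g(f_{g^{-1}h})=\mathsf{E}(u_g\Psi(g^{-1}h)u_h^*),\]
and the right hand side is a positive definite kernel in $g$ and $h$.
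Thus the formula $k(x,xg)=f_g(x)$ defines a positive definite kernel on almost every coset $x\Lambda$, and $k(\gamma x,\gamma x')=k(x,x')$ for $\gamma \in \Gamma$.

Choose a relatively compact Borel set $Y\subset I$ meeting each coset in exactly one point.
For $\gamma \in \Gamma$ and $z\in I/\Lambda$, let $y_\gamma=y_\gamma(z)$ be the point of $z\cap \gamma Y$.
Integrating against the invariant probability measure on $I/\Lambda$, we set
\[\Phi(\gamma,\gamma')=\int_{I/\Lambda}\rho(\gamma^{-1}\kappa(y_\gamma))\, k(y_\gamma,y_{\gamma'})\, \rho(\gamma'^{-1}\kappa(y_{\gamma'}))^*\, dz.\]
This kernel is positive definite and equals $1$ on the diagonal.
It depends only on $\gamma^{-1}\gamma'$ because $y_{\gamma_0\gamma}(\gamma_0z)=\gamma_0y_\gamma(z)$.
It therefore defines a normalized positive definite map $\Phi$ on $\Gamma$.

The element $y_\gamma^{-1}y_{\gamma'}$ lies in the finite set $\Lambda \cap Y^{-1}\gamma^{-1}\gamma'Y$.
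Hence $k(y_\gamma,y_{\gamma'})$ differs from $\rho(\kappa(y_\gamma)^{-1}\kappa(y_{\gamma'}))$ by $\lesssim_{\gamma^{-1}\gamma'}\delta^{1/5}$.
After this replacement, the integrand is within $2\delta$ of $\rho(\gamma^{-1}\gamma')$.
The theorem follows.
\end{proof}

\section{Splitting of central extensions}\label{sec-split}

Let $1\to C\to E\to \Gamma \to 1$ be a central extension of countable groups.
We write $\bar x$ for the image of $x\in E$ in $\Gamma$.

\begin{lem}\label{lem-random}
Suppose that $C$ is a subgroup of a compact metrizable abelian group $\widehat{C}$, written additively.
Let $N\colon E\to \widehat{C}$ be a random function whose law is invariant under left translations.
Suppose that almost surely,
\[N(xa)=N(x)+a\quad \text{and}\quad N(y)-N(x)\in C\quad \text{for all } x,y\in E \text{ and } a\in C.\]
Then the extension splits over a p.m.p.\ action of $\Gamma$.
\end{lem}

\begin{proof}
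Let $\Omega$ be the space of functions $\omega \colon E\to C$ with $\omega(e)=0$ and $\omega(xa)=\omega(x)+a$, equipped with the law of $N-N(e)$.
The formula $(x\omega)(y)=\omega(x^{-1}y)-\omega(x^{-1})$ defines a p.m.p.\ action of $E$ on $\Omega$, in which $C$ acts trivially.
The map $\beta(x,\omega)=-\omega(x^{-1})$ is a cocycle, and $\beta(a,\omega)=a$ for $a\in C$.
\end{proof}

The next criterion holds for any countable group $\Gamma$.

\begin{prop}\label{prop-crit}
Let $C$ be infinite cyclic with generator $z$.
Suppose that there are normalized positive definite functions $\phi_k\colon E\to \C$, $k\geq 1$, such that
\[\phi_k(z)=\exp(2\pi i\, 3^{-k})\quad \text{and}\quad \sum_k|1-\phi_k(x)|^{1/2}<\infty \quad \text{for all } x\in E.\]
Then the extension splits over a p.m.p.\ action of $\Gamma$.
\end{prop}

\begin{proof}
Let $f_k$ be independent, centered, circularly symmetric complex Gaussian processes on $E$ with $\E[f_k(y)\overline{f_k(x)}]=\phi_k(x^{-1}y)$.
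Their joint law is invariant under left translations.
Since $|\phi_k(z)|=1$, we have $f_k(xz)=\phi_k(z)f_k(x)$ almost surely.
Define $\theta_k(x)\in \R/\Z$ by $f_k(x)=|f_k(x)|\exp(2\pi i\theta_k(x))$, so that $\theta_k(xz)=\theta_k(x)+3^{-k}$.

We define $N_k\colon E\to \Z/3^k\Z$ inductively, starting from $N_0=0$.
Let $N_k(x)$ be the unique one of the three lifts of $N_{k-1}(x)$ for which
\begin{equation}\label{eq-digit}
\theta_k(x)-3^{-k}N_k(x)\in [0,1/3)+\Z.
\end{equation}
By induction, $N_k(xz)=N_k(x)+1$.
The $N_k$ define a random function $N$ from $E$ into the group $\Z_3$ of $3$-adic integers, whose law is invariant.
By Lemma \ref{lem-random}, it suffices to show that $N(y)-N(x)\in \Z$ almost surely, for fixed $x,y\in E$.

Let $\Delta_k\in [-1/2,1/2)$ represent $\theta_k(y)-\theta_k(x)$.
Then $|\Delta_k|\leq |f_k(y)-f_k(x)|/|f_k(x)|$.
The variable $|f_k(x)|^{-3/2}$ is integrable, so H\"older's inequality and the equivalence of Gaussian moments give
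\[\E|\Delta_k|\lesssim \Vert f_k(y)-f_k(x)\Vert_{L^2}\lesssim |1-\phi_k(x^{-1}y)|^{1/2}.\]
Hence $\sum_k\E|\Delta_k|<\infty$.

Let $r_k\in [0,1)$ be such that $r_k/3$ represents the left hand side of (\ref{eq-digit}) at our point $x$.
We define integers by $m_0=0$ and
\[\varepsilon_k=\lfloor r_k+3\Delta_k-3^{1-k}m_{k-1}\rfloor,\qquad m_k=m_{k-1}+3^{k-1}\varepsilon_k.\]
We claim that $N_k(y)\equiv N_k(x)+m_k$ modulo $3^k$.
Indeed, if this holds for $k-1$, then $N_k(x)+m_k$ is a lift of $N_{k-1}(y)$, and modulo $\Z$ we have
\[\theta_k(y)-3^{-k}(N_k(x)+m_k)=\tfrac13(r_k+3\Delta_k-3^{1-k}m_{k-1}-\varepsilon_k)\in [0,1/3).\]

The law of $f_k$ is invariant under multiplication by complex numbers of modulus one.
Thus $\theta_k(x)$ is uniformly distributed conditionally on $f_1,\ldots,f_{k-1}$ and $\Delta_k$.
So is $r_k$, which is congruent to $3\theta_k(x)-3^{1-k}N_{k-1}(x)$ modulo $\Z$.
For $r$ uniform in $[0,1)$ and $b\in \R$, we have $\E|\lfloor r+b\rfloor|=|b|$.
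It follows that
\[\E|\varepsilon_k|\leq 3\, \E|\Delta_k|+3^{1-k}\, \E|m_{k-1}|\leq 3\, \E|\Delta_k|+\sum_{j<k}3^{j-k}\, \E|\varepsilon_j|.\]
We sum over $k\leq l$ and use $\sum_{i\geq 1}3^{-i}=1/2$.
This gives $\sum_{k\leq l}\E|\varepsilon_k|\leq 6\sum_k\E|\Delta_k|$ for every $l$.
The integers $\varepsilon_k$ are therefore almost surely zero for large $k$.
Then $m_k$ is eventually constant, and its final value is $N(y)-N(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-split}]
We write $E=C\times \Gamma$ with the product
\[(a,\gamma)(a',\gamma')=(a+a'+c(\gamma,\gamma'),\gamma \gamma'),\]
where $c$ is a normalized $2$-cocycle taking finitely many values.
The extension splits over $\Omega$ if and only if there is a measurable map $b\colon \Gamma \times \Omega \to C$ with
\[c(\gamma,\gamma')=b(\gamma,\gamma'\omega)+b(\gamma',\omega)-b(\gamma \gamma',\omega),\]
the correspondence being $\beta((a,\gamma),\omega)=a+b(\gamma,\omega)$.
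The values of $c$ generate a finite direct sum of cyclic groups.
We can treat the components of $c$ separately and take the product of the resulting actions.
To get a splitting, we may thus assume that $C$ is cyclic.

If $C$ is finite, then we choose $N$ uniformly and independently on the cosets of $C$ in $E$, subject to $N(xa)=N(x)+a$, and apply Lemma \ref{lem-random}.

Let $C$ be infinite cyclic with generator $z$, and fix $k\geq 1$.
The function on $E$ which sends $z^l$ to $\exp(2\pi i\, 3^{-k}l)$ and vanishes outside $C$ is positive definite and invariant under conjugation.
Its GNS representation $\sigma$ generates a von Neumann algebra $M$ with separable predual and a tracial state $\tau$, and $\sigma(z)=\exp(2\pi i\, 3^{-k})$.
The map $\rho(\gamma)=\sigma(0,\gamma)$ has defect at most $2\pi 3^{-k}\Vert c\Vert_\infty$.
Let $\Phi \colon \Gamma \to M$ be given by Theorem \ref{thm-dil}.
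Pairing the two maps through the trace, much as in \cite{isw}, we set
\[\phi_k(x)=\tau(\Phi(\bar x)^*\sigma(x))\quad \text{for } x\in E.\]
Then $\phi_k(x^{-1}y)=\tau(\sigma(y)\Phi(\bar y^{-1}\bar x)\sigma(x)^*)$, so $\phi_k$ is positive definite.
We have $\phi_k(e)=1$ and $\phi_k(z)=\exp(2\pi i\, 3^{-k})$.
By Theorem \ref{thm-dil}, $|1-\phi_k(x)|$ is at most $3^{-k/5}$ times a constant independent of $k$.
Proposition \ref{prop-crit} now gives the splitting.

We return to a general $C$.
Taking the product with the Bernoulli shift $[0,1]^\Gamma$, we may assume that the action on $\Omega$ is free.
Choose a free p.m.p.\ action of $C$ on a space $\Omega'$, and let $E$ act on $\Omega'\times \Omega$ by
\[x(\omega',\omega)=(\beta(x,\omega)\omega',\bar x\omega).\]
This action is p.m.p.
For almost every $\omega$, the map $x\mapsto (\beta(x,\omega),\bar x)$ is a bijection from $E$ onto $C\times \Gamma$.
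The action is therefore free, and it has the same orbits as the product action of $C\times \Gamma$.
\end{proof}

\section{Measure equivalence}\label{sec-me}

We use the following standard facts, for which we refer to \cite{furman}:
\begin{itemize}
\item Groups with orbit equivalent free p.m.p.\ actions are measure equivalent, and so are any two lattices in one locally compact second countable group.
\item The measure equivalence class of a group does not change on passing to a subgroup of finite index or to a quotient by a finite normal subgroup.
\item Property (T) is invariant under measure equivalence.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm-qi}]
Let $E$ be a finitely generated group quasi-isometric to $X\times \R$.
By the main theorem of Kleiner and Leeb \cite{kl}, there is an exact sequence $1\to V\to E\to \Gamma \to 1$, where $V$ contains $\Z$ with finite index and $\Gamma$ is a uniform lattice in $\Isom(X)$.
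The maximal finite normal subgroup of $V$ is normal in $E$.
Dividing by it, we may assume that $V$ is infinite cyclic or infinite dihedral.

Let $C$ be the maximal infinite cyclic subgroup of $V$, which is normal in $E$.
Its centralizer $E_1$ has index at most two in $E$, and $E_1\cap V=C$.
Thus $E_1$ is a central extension by $C$ of a finite index subgroup $\Gamma_1$ of $\Gamma$.
The group $\Gamma_1$ is word hyperbolic, so the extension is bounded (\cite{nr}).
By Theorem \ref{thm-split}, $E_1$ is measure equivalent to $\Gamma_1\times \Z$.
Both $\Gamma_1\times \Z$ and $L\times \Z$ are lattices in $\Isom(X)\times \R$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-lie}]
Let $C$ be the center of $H$.
Since $C$ is infinite, the symmetric space of $\Ad(H)=H/C$ is Hermitian and $C$ contains $\Z$ with finite index.
Choose a uniform lattice $\Gamma$ in $\Ad(H)$, and let $E$ be its preimage in $H$.
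Then $E$ is a lattice in $H$, and $\Gamma \times \Z$ is a lattice in $\Ad(H)\times \R$.
It is enough to compare these two groups.

If $H$ has real rank one, then $\Ad(H)$ is isomorphic to $PU(m,1)$ for some $m\geq 1$, and $\Gamma$ is word hyperbolic.
By \cite{nr} and Theorem \ref{thm-split}, $E$ is measure equivalent to $C\times \Gamma$, and hence to $\Gamma \times \Z$.

If the real rank of $H$ is at least two, then $H$ has property (T), although its center is infinite (\cite[Section 3.5]{bhv}).
The lattice $E$ then has property (T) too.
The group $\Gamma \times \Z$ does not, so the two groups are not measure equivalent.
\end{proof}

\end{document}
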